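\documentclass[11pt,reqno]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\id}{\mathbf 1}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Front dynamics for the stochastic Cahn-Hilliard equation]{Diffusion, annihilation and nucleation of fronts for the stochastic Cahn-Hilliard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the low temperature scaling limit of the one dimensional Cahn-Hilliard equation with conservative space-time white noise. At temperature $\epsilon$, the equation is posed on a circle whose length $L=\rme^{(4/3+o(1))/\epsilon}$ is comparable to the correlation length, and it is observed at times of order $L^3/\epsilon$. The initial law is the Gibbs measure conditioned on any macroscopic event of positive limiting probability. We prove that the solution converges to an explicit reversible Markov process on step functions. In this process each domain diffuses at a rate inversely proportional to its length, and fronts are annihilated and created in pairs. The convergence holds through collisions and nucleations. In particular, the dynamic exponent of the model is three.
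\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

A one dimensional binary mixture at temperature $\epsilon$ is commonly modelled by the stochastic Cahn-Hilliard equation \cite{CH}, or Model B of \cite{HH},
\begin{equation}
\label{sch}
\partial_t u=\partial_x^2\Big(V'(u)-\frac12\partial_x^2u\Big)+\sqrt\epsilon\,\partial_x\dot W\;,\qquad V(u)=\frac14(u^2-1)^2\;,
\end{equation}
where $\dot W$ is a space-time white noise. The drift is the negative $H^{-1}$ gradient of the free energy $\mc F(u)=\int\rmd x\,[\frac14(\partial_xu)^2+V(u)]$, and both drift and noise conserve the mass locally. For small $\epsilon$ a typical configuration consists of domains where $u\approx\pm1$, separated by fronts with the shape $\pm\tanh$. Without noise, the speed of the fronts is exponentially small in their distances \cite{ABF,BX}. The evolution of large domains is therefore governed by the noise, and the basic problem is to describe it.

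Two kinds of rigorous results are available. Antonopoulou, Bl\"omker and Karali \cite{ABK} derive stochastic differential equations for several fronts in an interval, for a weak noise that is smooth in space and as long as the fronts stay apart. Bertini, Brassesco and Butt\`a \cite{BBB} treat white noise and a single front on the line. They show that the front survives up to times $\epsilon^{-\gamma}$, $\gamma<\frac23$, and has non-Markovian Gaussian fluctuations. On those time scales its displacement is still small compared with its width. Much more is known for the non-conservative Allen-Cahn equation, where a front performs a Brownian motion \cite{BDP,F,XZZ}; see also \cite{FV} for a formal description by annihilating particles. The arguments used there rest on a spectral gap transversal to the manifold of fronts. For \eqref{sch} this gap closes as the domains grow.

In physics there is a simple picture of what should happen. A front can move only if mass is carried to another front. The average of the noise current over a domain of length $\tau$ is a white noise in time of variance $\epsilon/\tau$, and this current shifts the two ends of the domain in the same direction. Measure space in units of a large length $L$ and time in units of $L^3/\epsilon$. The positions $\xi_i$ of the fronts should then satisfy
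\begin{equation}
\label{sde}
\rmd\xi_i=\frac{\rmd B_{i-1}}{2\sqrt{\ell_{i-1}}}+\frac{\rmd B_i}{2\sqrt{\ell_i}}\;,\qquad \ell_i=\xi_{i+1}-\xi_i\;,
\end{equation}
with independent Brownian motions $B_i$, and a domain should disappear when its length vanishes. Equations for the fronts of \eqref{sch} were derived formally in \cite{KO,KM}. The same mechanism, known as domain diffusion, is the accepted explanation of the $t^{1/3}$ coarsening law of the low temperature Kawasaki dynamics \cite{CKS,BK}.

Coarsening stops when the domains reach the equilibrium correlation length, because new domains are then nucleated as fast as old ones disappear. This length is exponentially large in $1/\epsilon$. The Gibbs measure on long intervals is studied in \cite{OWW}, and Bertini, Butt\`a and Di Ges\`u \cite{BBD} prove that on the scale of the correlation length its fronts converge to a Poisson process. On this scale the diffusion, annihilation and nucleation of fronts all contribute at leading order.

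We prove that \eqref{sch} has a scaling limit in this regime, and we identify it. The limit is the reversible Markov process obtained by gluing the systems \eqref{sde}, for all even numbers of fronts, along the configurations in which a domain has zero length. To our knowledge this is the first derivation of a macroscopic law of motion for the fronts of \eqref{sch} with thermal white noise, and the first that continues through collisions and nucleations.

A direct expansion around the fronts seems out of reach. The drift of a front would have to be computed up to an error exponentially small in $1/\epsilon$, and the solution does not stay uniformly close to a front profile, since the bulk crosses the potential barrier many times. We use instead the Dirichlet form of \eqref{sch} and the variational convergence of \cite{M,KS}; see \cite{GOS} for a recent use of this method for another conservative equation. The proof has three parts.

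First, we move the fronts by macroscopic distances along curves that almost preserve the Gibbs measure and exactly preserve the mass. To do so we describe each domain as the trajectory of a diffusion in the space variable, and stretch it by rescaling the Brownian motion that drives it. Second, we show that removing a microscopic domain has a negligible cost on the macroscopic time scale. This produces the gluing condition. Third, we prove that smooth functions of the field are dense in the domain of the glued form, which identifies the limit. This is needed because the number of fronts is unbounded and the coefficients in \eqref{sde} are singular.

The limit form is similar in structure to the one built by Konarovskyi and von Renesse \cite{KR} for coalescing and fragmenting particles. We also borrow several standard devices: the weighting of a derivative flow \cite{BJ}, the Gaussian rotation of Maurey and Pisier \cite{P}, Lipschitz truncation \cite{Ha}, and Neveu's erasure of the small branches of a tree \cite{N}.

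Our initial laws are absolutely continuous with respect to the Gibbs measure. We do not treat deterministic initial data, circles much shorter than the correlation length, or the single front on the line of \cite{BBB}.

\section{Notation and results}
\label{sec:2}

Let $E_0<E_1$ be the two lowest eigenvalues of $\mc H=-\frac\epsilon2\partial_a^2+\frac2\epsilon V(a)$ on $L^2(\bb R)$. Their splitting is classical \cite{Har,HS},
\begin{equation}
\label{rho}
\rho:=\frac{E_1-E_0}2=(1+o(1))\sqrt{\frac{32}{\pi\epsilon}}\;\rme^{-\frac4{3\epsilon}}\;,
\end{equation}
and $1/(2\rho)$ is the correlation length. We fix $\lambda>0$ and consider \eqref{sch} on a circle of length $L=L_\epsilon$, where
\[
\lim_{\epsilon\to0}\rho L=\lambda\;.
\]
We identify a loop $u$ with the function $\sigma(y)=u(Ly)$ on $\bb T=\bb R/\bb Z$, and study
\[
\sigma^\epsilon(y,t)=u\big(Ly,\epsilon^{-1}L^3t\big)\;.
\]
The Fourier coefficients of $\sigma$ are denoted by $\hat\sigma_k$, its mass by $m=\hat\sigma_0$, and its norm in $H^{-s}(\bb T)$ by $\|\sigma\|_{-s}$. The letters $c,C$ stand for positive constants independent of $\epsilon$, and $\epsilon$ is always taken small enough.

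Let $\mathbf W^{a,a'}_\tau$ be the measure of the Brownian bridge of length $\tau$ from $a$ to $a'$, with variance $\epsilon$ per unit length and with total mass equal to the heat kernel. The Gibbs measure, formally proportional to $\rme^{-2\mc F/\epsilon}$, is the probability
\[
\mu_\epsilon(\rmd u)\propto\exp\Big(-\frac2\epsilon\int_0^L\!\rmd x\,V(u)\Big)\int\!\rmd a\,\mathbf W^{a,a}_L(\rmd u)\;.
\]
Let $\mc C$ be the algebra of smooth functions of finitely many Fourier coefficients that are bounded with all their derivatives. For $F\in\mc C$ put
\[
\nabla F=\partial_y\frac{\delta F}{\delta\sigma}\in L^2(\bb T)\;,\qquad \mc E_\epsilon(F)=\frac12\int\!\rmd\mu_\epsilon\,\|\nabla F\|_2^2\;.
\]
Thus $|\rmd F[f]|\le C\|\nabla F\|_2\|f\|_{-1}$ when $f$ has zero mean.

We use the following known facts at fixed $\epsilon$. Equation \eqref{sch} has a unique global solution, $\mu_\epsilon$ is reversible, and the Dirichlet form of $\sigma^\epsilon$ is the closure of $(\mc E_\epsilon,\mc C)$. See \cite{DD,DDT} for Neumann conditions and \cite{Z} for well-posedness on the circle. On the circle the last two facts follow from \cite{AR}, since the diffusion associated with the closed form is a weak solution and solutions are pathwise unique.

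We next describe the limit. For even $n\ge0$, let $\Sigma_n$ be the set of functions from $\bb T$ to $\{-1,1\}$ with $n$ jumps, and let $\Sigma=\bigcup_n\Sigma_n$. We call the elements of $\Sigma$ profiles. Their jump points $\xi=(\xi_1,\dots,\xi_n)$, in cyclic order, serve as local coordinates. We denote a profile by $\xi$, or by $\sigma_\xi$ when it is regarded as an element of $L^2(\bb T)$. Its $i$-th domain is the arc from $\xi_i$ to $\xi_{i+1}$ and has length $\ell_i$; indices are taken modulo $n$. Let $\rmd\xi$ be the Lebesgue measure on $\Sigma_n$, which has total mass $2/n!$, and let
\[
\mu=\frac1{2\cosh\lambda}\sum_{n\text{ even}}\lambda^n\,\id_{\Sigma_n}\,\rmd\xi\;.
\]

The vector field $D_i=\partial_{\xi_i}+\partial_{\xi_{i+1}}$ translates the $i$-th domain and preserves $m$. We call its orbits \emph{slides}. If $n=2$, a slide is a circle. If $n\ge4$, it is a segment, at whose ends $\ell_{i-1}$ or $\ell_{i+1}$ vanishes, so that the end points belong to $\Sigma_{n-2}$. Set
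\begin{equation}
\label{form}
\Gamma(F)=\sum_{i=1}^n\frac{(D_iF)^2}{\ell_i}\quad\text{on }\Sigma_n\;,\qquad \mc E(F)=\frac18\int\!\rmd\mu\,\Gamma(F)\;.
\end{equation}
The domain $\mc W$ of $\mc E$ consists of the $F\in L^2(\mu)$ with the following two properties. On almost every slide, $F$ agrees with an absolutely continuous function, both almost everywhere and \emph{at the end points}. Moreover $\mc E(F)<\infty$.

We give $\mc W$ the norm $(\mc E(F)+\|F\|^2_{L^2(\mu)})^{1/2}$. It is complete, because a Cauchy sequence has a subsequence that converges in $H^1$ on almost every slide and also at its end points. Hence $(\mc E,\mc W)$ is a Dirichlet form, and it contains $\mc C$. We denote its Markov semigroup by $P_t$.

On each $\Sigma_n$, \eqref{form} is the form of the system \eqref{sde}. The condition at the end points couples these systems: a domain of zero length is forgotten, and conversely domains are born with zero length.

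Finally we define the fronts of a continuous loop $u$. Its phase at $x$ is the sign of $u$ at the last point $x'\le x$ where $|u(x')|\ge\frac12$, and is $+1$ if there is no such point. Let $\Pi(u)\in\Sigma$ be the phase as a function of $y=x/L$. The fronts of $u$ are the jumps of its phase.

\begin{theorem}
\label{t1}
Let $B\subset\Sigma$ be a Borel set with $\mu(B)>0$, and let $\sigma^\epsilon(0)$ have the law $\mu_\epsilon(\,\cdot\,|\,\Pi\in B)$. Let $\sigma(t)$ be the Markov process with semigroup $P_t$ and initial law $\mu(\,\cdot\,|\,B)$. The following holds as $\epsilon\to0$.
\begin{itemize}
\item[(i)] For every $t\ge0$, $\bb E\|\sigma^\epsilon(t)-\Pi(\sigma^\epsilon(t))\|_2^2\le C\epsilon$.
\item[(ii)] For all times $t_1,\dots,t_k$ and Borel sets $B_1,\dots,B_k\subset\Sigma$,
\[
\bb P\big(\Pi(\sigma^\epsilon(t_j))\in B_j\ \text{for all }j\big)\longrightarrow\bb P\big(\sigma(t_j)\in B_j\ \text{for all }j\big)\;.
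\]
\item[(iii)] The process $\sigma$ has a continuous version in $H^{-2}(\bb T)$, and $\sigma^\epsilon$ converges to it in law in $C(\bb R_+;H^{-2}(\bb T))$.
\end{itemize}
\end{theorem}

For instance, $B$ may prescribe the number of fronts and confine each of them to a small arc. Item (ii) gives the joint limit law of the number and the positions of the fronts at later times.

\begin{theorem}
\label{t2}
The form $(\mc E,\mc W)$ has the following properties.
\begin{itemize}
\item[(i)] The algebra $\mc C$ is dense in $\mc W$.
\item[(ii)] If $\mc E(F)=0$, then $F$ is a function of $m$. Consequently, for every $F\in L^2(\mu)$, $P_tF\to\mu(F\,|\,m)$ in $L^2(\mu)$ as $t\to\infty$.
\end{itemize}
\end{theorem}

The two theorems show that the long wavelength modes relax on the time scale $L^3/\epsilon\asymp\epsilon^{1/2}\rme^{4/\epsilon}$. In other words, the dynamic exponent is three.

\begin{corollary}
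\label{cor}
Let $\sigma^\epsilon$ be stationary with law $\mu_\epsilon$, and let $k\ne0$. Then $\bb E\big[\hat\sigma^\epsilon_k(t)\,\hat\sigma^\epsilon_{-k}(0)\big]$ converges to a continuous, strictly decreasing function of $t\ge0$ that tends to zero as $t\to\infty$.
\end{corollary}

Section \ref{sec:3} decomposes the Gibbs measure into independent domains. Section \ref{sec:4} constructs the curves along which the fronts are moved, and Section \ref{sec:5} treats the removal of a small domain. Theorem \ref{t1} is proved in Section \ref{sec:6}, with the help of Theorem \ref{t2}(i). Section \ref{sec:7}, which uses none of the intermediate results, contains the proof of Theorem \ref{t2}; the corollary is deduced at its end. Two lemmas on a one dimensional diffusion are proved in Appendix \ref{sec:A}.

\section{The Gibbs measure}
\label{sec:3}

\subsection{The transfer operator}

Let $\mc H^D$ be the operator $\mc H$ on $(-\frac12,\infty)$ with Dirichlet condition. Let $E$ be its lowest eigenvalue and $\psi>0$ the normalized eigenfunction. Let $\psi_0,\psi_1$ be the normalized eigenfunctions of $\mc H$ for $E_0,E_1$, taken positive on $(0,\infty)$. The first is even and the second is odd.

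Besides \eqref{rho}, we need the following standard semiclassical results \cite{HS}. The eigenvalues $E,E_0,E_1$ are $1+O(\epsilon)$, and all other eigenvalues of $\mc H$ and $\mc H^D$ exceed $\frac52$. Locally uniformly on $(-\frac12,\infty)$,
\begin{equation}
\label{wkb}
\psi(a)=\Big(\frac2{\pi\epsilon}\Big)^{\frac14}\frac{2}{1+a}\,\rme^{-d(a)/\epsilon}\,(1+O(\epsilon))\;,\qquad d(a)=\int_a^1\!\rmd s\,(1-s^2)\;,
\end{equation}
where the error term may be differentiated twice. The same formula holds for $\sqrt2\,\psi_0$ and $\sqrt2\,\psi_1$ on $(0,\infty)$.

Give a path $\gamma$ the weight $\exp(-\int\rmd x\,[\frac2\epsilon V(\gamma)-E])$, and let $\mathbf G^{a,a'}_\tau$ be $\mathbf W^{a,a'}_\tau$ multiplied by this weight. Then $\mu_\epsilon$ is the normalization of $\nu=\int\rmd a\,\mathbf G^{a,a}_L$. The $\mathbf G^{a,a'}_\tau$-measure of the paths that stay above $-\frac12$ is the kernel $k_\tau(a,a')$ of $\rme^{-\tau(\mc H^D-E)}$.

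The weighted measure of the Brownian paths from $a$ that first reach $-\frac12$ at a time in $\rmd\tau$ is $q_\tau(a)\,\rmd\tau$, where $q_\tau(a)=\frac\epsilon2\partial_{a'}k_\tau(a,-\frac12)$. Let $\mathbf R^a_\tau$ be the normalized law of these paths given $\tau$, and let $\mathbf P_\tau=\mathbf R^{1/2}_\tau$. We set
\[
c_\epsilon=\frac\epsilon2\,\psi'\big(-\tfrac12\big)\;,\qquad K=\epsilon^{-9/8}\;.
\]
The length $K$ is chosen so that $\epsilon K\to\infty$ and $\epsilon^{3/2}K\to0$.

\begin{lemma}
\label{mix}
Each of $E-E_0$, $E_1-E$ and $c_\epsilon\psi(\frac12)$ equals $(1+o(1))\rho$. Uniformly for $\tau\ge K/4$ and $a,a'\in[0,2]$,
\[
k_\tau(a,a')=(1+o(1))\,\psi(a)\psi(a')\;,\qquad q_\tau(a)=(1+o(1))\,c_\epsilon\psi(a)\;.
\]
In particular $q_\tau(\frac12)=(1+o(1))\rho$.
\end{lemma}

\begin{proof}
Green's identity on $(-\frac12,\infty)$ gives $(E-E_j)\langle\psi,\psi_j\rangle=(-1)^jc_\epsilon\psi_j(\frac12)$ for $j=0,1$. By \eqref{wkb}, both $\langle\psi,\psi_j\rangle$ and $\psi_j(\frac12)/\psi(\frac12)$ tend to $1/\sqrt2$. This proves the first assertion.

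Comparison with Brownian motion bounds the $L^2$ norms of $k_1(a,\cdot)$ and $q_1$ by $C\epsilon^{-1/4}$. Also $\langle\psi,q_1\rangle=c_\epsilon$. By the spectral gap of $\mc H^D$, the kernels $k_\tau$ and $q_\tau$ differ from $\psi(a)\psi(a')$ and $c_\epsilon\psi(a)$ by at most $C\epsilon^{-1/2}\rme^{-\tau}$. These main terms exceed $\rme^{-C/\epsilon}$, and $\epsilon K\to\infty$.
\end{proof}

\subsection{Decomposition into domains}

A positive domain of a loop starts at the value $\frac12$ and ends at the first visit to $-\frac12$. For $\xi\in\Sigma_n$ with $n\ge2$, let $\mathbf P_\xi$ be the law of the loop obtained by concatenating independent paths with laws $\mathbf P_{L\ell_i}$, each multiplied by the sign of its domain. The strong Markov property in the variable $x$ gives
\begin{equation}
\label{dec}
\nu(\Pi\in\rmd\xi,\ \rmd u)=\prod_{i=1}^n\big[L\,q_{L\ell_i}(\tfrac12)\big]\,\rmd\xi\;\mathbf P_\xi(\rmd u)\;.
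\end{equation}
Here the two parts of the domain containing the origin are joined by means of $\int\rmd a\,k_\tau(\frac12,a)q_{\tau'}(a)=q_{\tau+\tau'}(\frac12)$. The next statement is the analogue on the circle of a result in \cite{BBD}.

\begin{proposition}
\label{static}
We have $\nu(1)\to2\cosh\lambda$, and the law of $\Pi$ under $\mu_\epsilon$ converges to $\mu$ in total variation. Moreover,
\[
\int\!\rmd\mu_\epsilon\,\|\sigma-\Pi(\sigma)\|_2^2\le16\int\!\rmd\mu_\epsilon\,V(\sigma(0))\le C\epsilon\;.
\]
\end{proposition}

\begin{proof}
The Golden-Thompson inequality gives $\Tr\rme^{-\mc H}\le C$, and then also $\Tr\rme^{-\mc H^D}\le C$. Hence, by Lemma \ref{mix},
\[
\nu(1)=\Tr\rme^{-L(\mc H-E)}\to\rme^\lambda+\rme^{-\lambda}\;,\qquad \nu\big(\min u>-\tfrac12\big)=\Tr\rme^{-L(\mc H^D-E)}\to1\;.
\]
Also $\nu(\max|u|<\frac12)\to0$, so each of the two profiles in $\Sigma_0$ has $\nu$-measure tending to $1$. For $n\ge2$ the product in \eqref{dec} tends pointwise to $\lambda^n$. Scheff\'e's lemma gives the convergence in total variation.

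In a positive domain $u\ge-\frac12$, so that $|u-1|\le2|u^2-1|$; negative domains are symmetric. Finally, $\frac2\epsilon V\le\mc H$ gives
\[
\int\!\rmd\mu_\epsilon\,V(\sigma(0))\le\frac\epsilon2\,\frac{\Tr\mc H\rme^{-L\mc H}}{\Tr\rme^{-L\mc H}}\le C\epsilon\;.\qedhere
\]
\end{proof}

In particular $\mu_\epsilon\to\mu$ weakly on $L^2(\bb T)$.

\subsection{The process $X$}

The ground state transform of $\mc H^D$ is the diffusion
\begin{equation}
\label{X}
\rmd X=b(X)\,\rmd x+\sqrt\epsilon\,\rmd B\;,\qquad b=\epsilon\,\psi'/\psi\;,
\end{equation}
on $(-\frac12,\infty)$. The function $b(a)-\epsilon/(a+\frac12)$ is smooth up to $-\frac12$. Thus, like a three dimensional Bessel process, $X$ can start at $-\frac12$ but never visits this point at a positive time. The next two lemmas are proved in Appendix \ref{sec:A}.

\begin{lemma}
\label{drift}
On $(-\frac12,\frac12]$ we have $b\ge\frac12$ and $b'\le2$. On $[\frac12,\infty)$ we have $b'\le-\frac12$ and $|b(a)|\le C(\epsilon+|a-1|+|a-1|^2)$. On $[\frac12,\frac34]$ we have $b>0$.
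\end{lemma}

\begin{lemma}
\label{shape}
Let $X(0)=\pm\frac12$, and let $\alpha=\operatorname{artanh}\frac12$.
\begin{itemize}
\item[(i)] For $1\le p\le8$, $\bb E|X(x)-1|^p\le C(\epsilon^{p/2}+\rme^{-cx})$.
\item[(ii)] The difference $X(x)-\tanh(x\pm\alpha)$ tends to zero in probability, in $L^3\cap L^4$ on any interval of length at most $6K$, and in $L^\infty$ on any interval of unit length. This holds uniformly in the choice of the interval.
\item[(iii)] Uniformly for $\tau\ge2K$, the law under $\mathbf P_\tau$ of the path on $[0,\tau-K]$ is at total variation distance $o(1)$ from that of $X$ started at $\frac12$. The same holds for the reversed path and $X$ started at $-\frac12$.
\end{itemize}
\end{lemma}

\section{Moving the fronts}
\label{sec:4}

We first couple the laws $\mathbf P_\tau$ so that the path depends on $\tau$ in a differentiable way.

\begin{lemma}
\label{stretch}
There are an event $A$ with $\bb P(A)\to1$ and random paths $Y_\tau\colon[0,\tau]\to\bb R$, $5K\le\tau\le L$, with the following properties, uniformly in $\tau$.
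\begin{itemize}
\item[(i)] $\bb P(A,\ Y_\tau\in\cdot\,)\le(1+o(1))\,\mathbf P_\tau$.
\item[(ii)] The initial and the final portion of $Y_\tau$ of length $K-1$ do not depend on $\tau$.
\item[(iii)] The primitive $I_\tau(x)=\int_0^xY_\tau$ is Lipschitz in $(\tau,x)$, with a random constant, and
\[
\bb E\,\id_A\Big[\Big|\frac{\rmd}{\rmd\tau}I_\tau(\tau)-1\Big|^4+\frac1L\int_0^\tau\!\rmd x\,\big(|\partial_\tau I_\tau(x)|^4+|Y_\tau(x)-1|^4\big)\Big]\to0\;.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The path $Y_\tau$ has four pieces, of lengths $K$, $s=\tau-3K$, $K$ and $K$. The first three form a solution of \eqref{X} started at $\frac12$. They are driven by $B^1$, $\sqrt s\,B^2(\cdot/s)$ and $B^3$ respectively, where the $B^j$ are independent Brownian motions that do not depend on $\tau$. Let $a_\tau$ be the value at the end of the third piece. Given the $B^j$, let $\zeta$ have the law $\mathbf R_K^{a_{5K}}$. The fourth piece is
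\[
\zeta(x)+(a_\tau-a_{5K})(1-x)^+\;,\qquad 0\le x\le K\;.
\]
Item (ii) is clear.

\smallskip\noindent
\emph{Step 1: derivatives.} Write the second piece as $v_s(y)$, $y\in[0,1]$, so that $\rmd v_s=s\,b(v_s)\rmd y+\sqrt{\epsilon s}\,\rmd B^2$. In the equation for $w=(v_s+\frac12)/\sqrt s$ the noise does not depend on $s$. The drift is $\epsilon/w$ plus a smooth function of $(s,w)$, and its derivative in $w$ is at most $2s$. By Gronwall's lemma, $v_s$ has a version that is locally Lipschitz in $s$, uniformly in $y$. The same follows for the third piece, since $b'\le2$.

For fixed $s$ the path almost surely avoids $-\frac12$, so the derivatives solve the variational equations. In the original variable $x$, with $B$ the Brownian motion that drives $Y=Y_\tau$, the function $z=s\,\partial_sv_s$ starts at zero and solves
\[
\rmd z=b'(Y)z\,\rmd x+b(Y)\,\rmd x+\tfrac12\sqrt\epsilon\,\rmd B\;.
\]
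The derivative of the third piece is $J\bar z/s$, where $\bar z$ is the final value of $z$, $\rmd J=b'(Y)J\,\rmd x$ and $J(0)=1$.

Choose a smooth nonincreasing $\vartheta$ with $\vartheta'=-6$ on $[-\frac12,\frac12]$ and $\vartheta=0$ on $[\frac34,\infty)$. By Lemma \ref{drift},
\begin{equation}
\label{lyap}
b'+b\,\vartheta'\le-c\big(1+b\,\id_{\{a\le1/2\}}\big)\;.
\end{equation}
It\^o's formula for $\rme^{4\vartheta(Y)}J^4$ then gives $\bb E[J(x)^4\,|\,B^1,B^2]\le C\rme^{-cx}$. By \eqref{lyap} and Young's inequality, the drift of $\rme^{4\vartheta(Y)}z^4$ is at most
\[
-c\,z^4+C\big(\epsilon+b(Y)\id_{\{Y\le1/2\}}+b(Y)^4\id_{\{Y>1/2\}}\big)\;.
\]
The expected integral of the bracket over $[x,x+1]$ tends to zero, uniformly for $x\ge K$. For its last term this follows from Lemmas \ref{drift} and \ref{shape}(i). For its middle term, It\^o's formula for $\vartheta(Y)$ gives the bound $C\,\bb P(Y(x)<\frac34)+C\epsilon$. Therefore
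\begin{equation}
\label{zest}
\sup_{\tau,x}\bb E\,z(x)^4\to0\;.
\end{equation}
It follows that
\[
\bb E\sup_\tau|a_\tau-a_{5K}|\le C\int_K^L\!\rmd s\,\frac{\rme^{-cK}}s=o(\epsilon^2)\;.
\]

\smallskip\noindent
\emph{Step 2: the law.} The measure $\mathbf P_\tau$ has the density
\begin{equation}
\label{dens}
\frac{\psi(\frac12)\,q_K(a)}{\psi(a)\,q_\tau(\frac12)}\;,\qquad a=X(\tau-K)\;,
\end{equation}
with respect to the law of $X$ on $[0,\tau-K]$ followed by a path with law $\mathbf R^a_K$. By Lemma \ref{mix} this density is $1+o(1)$ when $a\in[0,2]$. In particular the law of $Y_{5K}$ is at distance $o(1)$ from $\mathbf P_{5K}$. By Step 1 and Lemma \ref{shape}, the event
\[
A=\Big\{\sup_\tau|a_\tau-a_{5K}|\le\epsilon^2,\quad\max_{[0,1]}|\zeta-1|\le\frac12,\quad\int_0^K|\zeta-1|^4\le K\Big\}
\]
has probability tending to one.

The shift in the fourth piece acts on $[0,1]$ only. It maps the Brownian bridge from $a_{5K}$ to $\zeta(1)$ onto the bridge from $a_\tau$ to $\zeta(1)$. On $A$ it changes the heat kernel and the weight by factors $\rme^{O(\epsilon)}$. Moreover $q_K(a_\tau)/q_K(a_{5K})\to1$, by Lemma \ref{mix} and \eqref{wkb}. Given the $B^j$, the law of the fourth piece on $A$ is therefore at most $(1+o(1))\mathbf R^{a_\tau}_K$. Together with \eqref{dens} this proves (i).

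\smallskip\noindent
\emph{Step 3: the primitive.} Let $e_\tau$ be the sum of $\int_0^1\rmd y\,(|v_s-1|+|z|)$ and of the $L^1$ norms of the $\tau$-derivatives of the last two pieces. By Step 1 and Lemma \ref{shape}(i), $\bb E\,e_\tau^4\to0$. For $x=K+sy$ in the second piece,
\[
\partial_\tau I_\tau(x)=\int_0^y(v_s-1+z)-y\,(v_s(y)-1)\;.
\]
For later $x$, $\partial_\tau I_\tau(x)$ equals $\int_0^1(v_s+z)-Y_\tau(x)$ plus an integral of the derivatives of the last two pieces. Hence
\[
|\partial_\tau I_\tau(x)|\le e_\tau+|Y_\tau(x)-1|\;,\qquad\Big|\frac{\rmd}{\rmd\tau}I_\tau(\tau)-1\Big|\le e_\tau\;.
\]
Item (iii) now follows from Lemma \ref{shape}(i), the definition of $A$, and $K/L\to0$.
\end{proof}

Fix $n\ge2$; constants may now depend on $n$. Take $n$ independent copies of this construction, and from now on let $A$ be the event that all $n$ good events occur. Let $\Sigma_n^\epsilon$ be the set of profiles in $\Sigma_n$ whose lengths are all at least $5K/L$. For $\xi\in\Sigma_n^\epsilon$, let $\sigma^\epsilon_\xi$ be the concatenation of the paths $\pm Y_{L\ell_i}$, regarded as a function on $\bb T$. By Lemma \ref{stretch}(i),
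\begin{equation}
\label{tv}
\bb P(A,\ \sigma^\epsilon_\xi\in\cdot\,)\le(1+o(1))\,\mathbf P_\xi\;,
\end{equation}
so the two laws are at total variation distance $o(1)$. By \eqref{dec}, uniformly in $\Phi\ge0$,
\begin{equation}
\label{dom}
\int_{\Sigma^\epsilon_n}\!\mu(\rmd\xi)\,\bb E\big[\id_A\Phi(\sigma^\epsilon_\xi)\big]\le(1+o(1))\int_{\{\Pi\in\Sigma_n\}}\!\rmd\mu_\epsilon\,\Phi\;.
\end{equation}

Let $\varsigma_i$ be the sign of the domain to the left of $\xi_i$, and write $\partial_i=\partial_{\xi_i}$. Then $\partial_i\sigma_\xi=2\varsigma_i\delta_{\xi_i}$.

\begin{lemma}
\label{tangent}
Uniformly for $\xi\in\Sigma^\epsilon_n$, $\ \bb E\big[\id_A\|\partial_i\sigma^\epsilon_\xi-\partial_i\sigma_\xi\|_{-1}^4\big]\to0$.
\end{lemma}

\begin{proof}
Cut the circle at $\xi_{i-1}$, and let $h$ be the primitive of $\sigma^\epsilon_\xi$ that vanishes there. Let $I$ and $\tilde I,\tilde Y$ refer to the domains $i-1$ and $i$. The function $\varsigma_i\partial_ih$ equals
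\[
\partial_\tau I\;,\qquad \frac{\rmd}{\rmd\tau}I_\tau(\tau)+\partial_\tau\tilde I+\tilde Y\;,\qquad\frac{\rmd}{\rmd\tau}I_\tau(\tau)+\frac{\rmd}{\rmd\tau}\tilde I_\tau(\tau)
\]
on the domain $i-1$, on the domain $i$, and from $\xi_{i+1}$ on, respectively. For $\sigma_\xi$ the corresponding values are $0,2,2$. The $H^{-1}$ norm of a distribution is bounded by a constant times the sum of the $L^2$ norm of such a primitive and the modulus of the total mass. The claim follows from Lemma \ref{stretch}(iii).
\end{proof}

The mass $M(\xi)=\int\sigma^\epsilon_\xi$ is not exactly constant along $D_i$. We correct this by using the random vector field
\begin{equation}
\label{Deps}
D_i^\epsilon=\frac1{2\varsigma_i}\big(\partial_iM\;\partial_{i+1}-\partial_{i+1}M\;\partial_i\big)\;.
\end{equation}
It satisfies $D^\epsilon_iM=0$. It is also divergence free: $\int\rmd\xi\,D_i^\epsilon\Phi=0$ for every Lipschitz $\Phi$ with compact support, as one sees by approximating $M$ with smooth functions. By Lemma \ref{tangent}, its two coefficients tend to $1$ in $L^4(\id_A\bb P)$, and
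\begin{equation}
\label{Dconv}
\bb E\big[\id_A\|D^\epsilon_i\sigma^\epsilon_\xi-D_i\sigma_\xi\|_{-1}^2\big]\to0\;,
\end{equation}
uniformly on $\Sigma_n^\epsilon$.

\section{Removing a small domain}
\label{sec:5}

Let $n\ge4$ and fix an index $j$. We call $\phi(\xi)$ a \emph{$j$-test function} if it is smooth up to the boundary $\{\ell_j=0\}$, is supported in a coordinate patch, and all lengths other than $\ell_j$ are bounded away from zero on its support. Let $\chi_\epsilon$ be the function that rises linearly from $0$ to $1$ on the interval $[5K/L,(5K+\epsilon)/L]$ and is constant on either side. Let $\xi'\in\Sigma_{n-2}$ be obtained from $\xi$ by deleting $\xi_j$ and $\xi_{j+1}$. For a bounded $F_\epsilon$ we write $\bar F_\epsilon(\xi)$ for its conditional expectation under $\mu_\epsilon$ given $\Pi=\xi$. By \eqref{dec}, this is $\int\rmd\mathbf P_\xi\,F_\epsilon$ when $\xi\notin\Sigma_0$.

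\begin{proposition}
\label{remove}
Let $F_\epsilon\in\mc C$ satisfy $\sup|F_\epsilon|+\mc E_\epsilon(F_\epsilon)\le C$. For every $j$-test function $\phi$,
\[
\lim_{\epsilon\to0}\int\!\rmd\xi\,\chi_\epsilon'(\ell_j)\,\phi(\xi)\,\big[\bar F_\epsilon(\xi)-\bar F_\epsilon(\xi')\big]=0\;.
\]
\end{proposition}

We shall deform the small domain into the surrounding phase. The deformation has speed $O(K/L)$ in $H^{-1}$, and the laws along it have density at most $L^{2-c}$ with respect to $\mu_\epsilon$. This leaves enough room to ignore factors $\rme^{C\delta/\epsilon}$ with $\delta$ small.

\begin{proof}
By symmetry we assume that the $j$-th domain is negative. We consider $\xi$ in the support of $\chi_\epsilon'(\ell_j)\phi$, so that $L\ell_j\in[5K,5K+\epsilon]$.

\smallskip\noindent
\emph{Step 1: the window.} Let $U$ be an independent uniform variable on $[0,\epsilon]$, and put $p=L\xi_j-K/2-U$. The \emph{window} is the interval $[p,p+6K]$. It contains the small domain, with margins of length about $K/2$. Let $\gamma_0\colon[0,6K]\to\bb R$ be the portion of the loop $\sigma^0=\sigma^\epsilon_\xi$ in the window, and let $a,a'$ be its end values. Write $\mathbf G=\mathbf G^{a,a'}_{6K}$.

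Given the variables introduced so far, let $\gamma_1$ have the law $\mathbf G(\,\cdot\,,\min\gamma>-\frac12)/k_{6K}(a,a')$. Let $\sigma^1$ be the loop obtained on replacing $\gamma_0$ by $\gamma_1$. By Lemma \ref{stretch}(ii), the window and the paths $\gamma_0,\gamma_1$ do not depend on the coordinate $s=\xi_{j+2}$.

Given $\xi$ and $U$, the law of $\sigma^1$ is at distance $o(1)$ from $\mathbf P_{\xi'}$. Indeed, by \eqref{tv} we may suppose that $\sigma^0$ has the law $\mathbf P_\xi$. The law of the merged domain of $\sigma^1$ is then the weighted first passage measure multiplied by
\[
\frac{q_{\tau_1}(a)}{q_{L\ell_{j-1}}(\frac12)}\cdot\frac1{k_{6K}(a,a')}\cdot\frac{k_{\tau_2}(\frac12,a')}{q_{L\ell_{j+1}}(\frac12)}\;,
\]
where $\tau_1,\tau_2$ are the two margins. By Lemma \ref{mix} this factor is $(1+o(1))/\rho$ when $a,a'\in[0,2]$. By Lemma \ref{shape}, the latter event has probability tending to one.

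\smallskip\noindent
\emph{Step 2: the deformation.} Let $x_*=3K-\alpha$. For $-\infty\le R\le R_0=5K/2$, let $\varphi_R$ be the function $\tanh(|x-x_*|-R)$ on $[0,6K]$, plus the affine function, of size $O(\rme^{-K/2})$, that makes both end values equal to $1$. In particular $\varphi_{-\infty}=1$. Uniformly in $R$,
\[
S(\varphi_R):=\int\!\rmd x\,\Big[\frac12(\varphi_R')^2+2V(\varphi_R)\Big]=2\,d(-\tanh R)+o(1)\le\frac83+o(1)\;,
\]
and $S(\varphi_{R_0})\to\frac83$. Define
\[
\|w\|_*=\|w\|_{L^3}+\|w\|_{L^4}+|w(0)|+|w(x_*)|+|w(6K)|\;,
\]
and put $w_0=\gamma_0-\varphi_{R_0}$ and $w_1=\gamma_1-1$. Fix a small $\delta>0$, and let $A'$ be the intersection of $A$ with $\{\|w_0\|_*\le\delta,\ \|w_1\|_*\le\delta\}$. This event does not depend on $s$. By Lemma \ref{shape}, applied from both ends of the domains that meet the window, and by Step 1, $\bb P(A')\to1$ uniformly in $\xi$.

Let $\mathbf N$ be the Gaussian probability obtained by weighting the Brownian bridge on $[0,6K]$ from $a-1$ to $a'-1$ with $\exp(-\frac2\epsilon\int w^2)$. Its mean $\bar w$ decays exponentially away from the end points, so $\|\bar w\|_*\le C\delta$ on $A'$. For $r\in[0,\frac12]$ define
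\[
\gamma_r=\varphi_{R_0}+\bar w+\cos(\pi r)(w_0-\bar w)+\sin(\pi r)(w_1-\bar w)\;.
\]
For $r\in[\frac12,1]$ define $\gamma_r=\varphi_{R(r)}+w_1$, where $R(r)$ decreases from $R_0$ to $-\infty$ at constant speed for the $L^1$ distance between the functions $\varphi_R$. Put $R(r)=R_0$ for $r\le\frac12$.

The curve $\gamma_r$ joins $\gamma_0$ to $\gamma_1$ and keeps the end values fixed. On $A'$ it satisfies $\|\gamma_r-\varphi_{R(r)}\|_*\le C\delta$ and $\|\partial_r\gamma_r\|_{L^1}\le CK$. Let $\sigma^r$ be the loop with $\gamma_r$ in the window. On $A'$,
\begin{equation}
\label{speed}
\|\partial_r\sigma^r\|_{-1}\le CK/L\;.
\end{equation}

\smallskip\noindent
\emph{Step 3: the law of $\sigma^r$.} We claim that, for $\varphi=\varphi_R$ and on the set $\{\|w\|_*\le C\delta\}$,
\begin{equation}
\label{gauss}
\mathbf G(\varphi+\rmd w)=\exp\Big(-\frac{S(\varphi)+O(\delta)}\epsilon\Big)\,\mathbf N(\rmd w)\;.
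\end{equation}
By the Cameron-Martin formula, the ratio of the two measures is
\[
\mc Z\,\rme^{6K(E-1)}\exp\Big\{-\frac1\epsilon\Big[S(\varphi)+\int\!\varphi'\,\rmd w+\int\!\rmd x\,\mc R\Big]\Big\}\;,
\]
where
\[
\mc R=2V'(\varphi)w+(V''(\varphi)-2)w^2+2\varphi w^3+\tfrac12w^4\;.
\]
Here $\mc Z$ is Mehler's kernel for $-\frac\epsilon2\partial_w^2+\frac2\epsilon w^2-1$ at time $6K$, so $\mc Z=\rme^{O(\delta)/\epsilon}$. Also $K(E-1)=o(1/\epsilon)$. The functions $V'(\varphi)$ and $V''(\varphi)-2$ are bounded in $L^1\cap L^\infty$, and so is $\varphi''$, apart from a bounded atom at $x_*$. Integration by parts and H\"older's inequality show that both integrals are $O(\delta)$. This proves \eqref{gauss}.

Consider the measure $\mathbf Q=\chi_\epsilon'(\ell_j)\id_{\operatorname{supp}\phi}\,\rmd\xi\otimes\id_{A'}\bb P$, whose total mass is bounded. Let $\mc O_p$ be the set of loops with values in $[\frac12,\frac32]$ at both ends of the window and with exactly $n-2$ fronts outside it. Membership in $\mc O_p$ depends only on the part $u_{\rm out}$ of the loop outside the window. By the Markov property, the restriction of $\nu$ to $\mc O_p$ has the form $\mathbf O_p(\rmd u_{\rm out})\,\mathbf G(\rmd\gamma)$.

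We have $\chi'_\epsilon\le L/\epsilon$, and the density of $p$ given $\xi$ is at most $1/\epsilon$. By \eqref{dom}, the $\mathbf Q$-law of $(p,\sigma^0)$ is thus at most $C\epsilon^{-2}L\,\rmd p\,\mathbf O_p\,\mathbf G$. On $A'$ we also have $k_{6K}(a,a')\ge\rme^{-C\delta/\epsilon}$. Since $L^2=\rme^{(S(\varphi_{R_0})+o(1))/\epsilon}$, formula \eqref{gauss} bounds the $\mathbf Q$-law of $(p,u_{\rm out},w_0,w_1)$ by
\[
\rme^{C\delta/\epsilon}\,\frac{\rmd p}L\,\mathbf O_p(\rmd u_{\rm out})\,\mathbf N(\rmd w_0)\,\mathbf N(\rmd w_1)\;.
\]
Under $\mathbf N\otimes\mathbf N$ the path $\gamma_r-\varphi_{R(r)}$ has the law $\mathbf N$, by the rotation invariance of Gaussian measures. Using \eqref{gauss} again, we find that the $\mathbf Q$-law of $(p,\sigma^r)$ is at most
\[
\exp\Big(\frac{S(\varphi_{R(r)})+C\delta}\epsilon\Big)\,\frac{\rmd p}L\;\id_{\mc O_p}\,\nu\;.
\]

We now integrate over $p$. If $\tanh R(r)\le\frac34$, then $S(\varphi_{R(r)})\le2d(-\frac34)+o(1)$, and $2d(-\frac34)=\frac{245}{96}<\frac83$. Otherwise $\gamma_r(x_*)<-\frac12$ on $A'$, so the window contains a front of $\sigma^r$. For a given loop, the set of $p$ for which the loop is in $\mc O_p$ and has a front in the window has measure at most $CK$. Indeed, if $p_0$ is in this set, all fronts but $n-2$ lie in the window of $p_0$. We thus gain a factor $CK/L$ in the second case. For $\delta$ small enough, both cases give
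\begin{equation}
\label{room}
\mathbf Q(\sigma^r\in\cdot\,)\le L^{2-c}\,\mu_\epsilon\;,\qquad 0\le r\le1\;.
\end{equation}

\smallskip\noindent
\emph{Step 4: restoring the mass.} Let $M$ be the mass of $\sigma^r$, as a function of $r$ and of $s=\xi_{j+2}$. The derivative $\partial_s\sigma^r=\partial_s\sigma^0$ does not depend on $r$, and $\partial_r\sigma^r$ does not depend on $s$. An integration by parts in $s$ gives
\begin{align*}
\int\!\rmd s\,\phi\,\partial_sM\,\big[F_\epsilon(\sigma^1)-F_\epsilon(\sigma^0)\big]
&=\int_0^1\!\rmd r\!\int\!\rmd s\,\phi\;\rmd F_\epsilon(\sigma^r)\big[\partial_sM\,\partial_r\sigma^r-\partial_rM\,\partial_s\sigma^r\big]\\
&\quad-\int_0^1\!\rmd r\!\int\!\rmd s\,\partial_s\phi\;\partial_rM\;F_\epsilon(\sigma^r)\;.
\end{align*}
Multiply by $\chi'_\epsilon(\ell_j)\id_{A'}$, integrate over the other coordinates, and take expectations. By \eqref{speed}, the last term is $O(K/L)$.

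In the first term on the right, the argument of $\rmd F_\epsilon$ has zero mean, and its $H^{-1}$ norm is at most $C\|\partial_s\sigma^0\|_{-1}K/L$. By the Cauchy-Schwarz inequality, Lemma \ref{tangent} and \eqref{room}, this term is bounded by
\[
C\,\frac KL\,\big(L^{2-c}\,\mc E_\epsilon(F_\epsilon)\big)^{1/2}\to0\;.
\]
On the left, $\partial_sM\to2\varsigma_{j+2}$ in $L^1(\id_A\bb P)$ by Lemma \ref{tangent}. The proposition follows from $\bb P(A')\to1$, \eqref{tv} and Step 1.
\end{proof}

\section{Convergence of the process}
\label{sec:6}

\begin{proposition}
\label{lower}
Let $F_\epsilon$ be uniformly bounded, with $\sup_\epsilon\mc E_\epsilon(F_\epsilon)<\infty$. Suppose that $F\in L^\infty(\mu)$ and that $\int\rmd\mu_\epsilon\,F_\epsilon g\to\int\rmd\mu\,Fg$ for all $g\in\mc C$. Then $F\in\mc W$ and $\mc E(F)\le\liminf\mc E_\epsilon(F_\epsilon)$.
\end{proposition}

\begin{proof}
By approximation and smooth truncation we may assume $F_\epsilon\in\mc C$. We may also assume that the lower limit is a limit. By Proposition \ref{static}, $\bar F_\epsilon\to F$ weakly$^*$ in $L^\infty(\mu)$.

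For $\xi\in\Sigma^\epsilon_n$ put
\[
Z_i^\epsilon(\xi)=\bb E\big[\id_A\,\rmd F_\epsilon(\sigma^\epsilon_\xi)[D_i\sigma_\xi]\big]\;,
\]
and put $Z_i^\epsilon=0$ on the rest of $\Sigma_n$. Up to its sign, $\rmd F_\epsilon[D_i\sigma_\xi]$ is twice the integral of $\nabla F_\epsilon$ over the $i$-th domain. Bessel's inequality and \eqref{dom} therefore give, for every fixed $N$,
\[
\frac18\sum_{2\le n\le N}\int_{\Sigma_n}\!\rmd\mu\,\sum_i\frac{(Z^\epsilon_i)^2}{\ell_i}\le(1+o(1))\,\mc E_\epsilon(F_\epsilon)\;.
\]
Along a subsequence, $Z_i^\epsilon$ converges weakly in $L^2(\Sigma_n)$ to some $Z_i$, for all $n$ and $i$, and
\[
\frac18\int\!\rmd\mu\,\sum_i\frac{Z_i^2}{\ell_i}\le\lim\mc E_\epsilon(F_\epsilon)\;.
\]

Let $n\ge4$, let $j=i-1$, and let $\phi$ be a $j$-test function. Since the field \eqref{Deps} is divergence free,
\[
\bb E\,\id_A\int\!\rmd\xi\;D_i^\epsilon\big[\chi_\epsilon(\ell_j)\,\phi(\xi)\,F_\epsilon(\sigma^\epsilon_\xi)\big]=0\;.
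\]
We pass to the limit in the three terms given by the product rule.

When the derivative falls on $F_\epsilon$, we use that $D_i^\epsilon\sigma^\epsilon_\xi-D_i\sigma_\xi$ has zero mean. By \eqref{Dconv} and \eqref{dom}, the term converges to $\int\rmd\xi\,\phi Z_i$. When it falls on $\phi$, the term converges to $\int\rmd\xi\,F\,D_i\phi$, by \eqref{tv}. When it falls on $\chi_\epsilon$, we use that $D_i^\epsilon\ell_j\to1$ in $L^1(\id_A\bb P)$. The term is then $\int\rmd\xi\,\chi'_\epsilon(\ell_j)\phi\,\bar F_\epsilon(\xi)+o(1)$, and by Proposition \ref{remove} we may replace $\bar F_\epsilon(\xi)$ by $\bar F_\epsilon(\xi')$. We obtain
\begin{equation}
\label{green}
\int\!\rmd\xi\,\big(\phi\,Z_i+F\,D_i\phi\big)+\int_{\{\ell_{i-1}=0\}}\phi(\xi)\,F(\xi')\prod_{k\ne i}\rmd\xi_k=0\;.
\end{equation}

Thus $D_iF=Z_i$, and on almost every slide $F$ is absolutely continuous and takes the required value at the end point where $\ell_{i-1}=0$. For $n=2$ the same argument applies without $\chi_\epsilon$, with $\phi$ of compact support and no boundary term.

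Finally, $\mu_\epsilon$, $\mc E_\epsilon$ and $\mc C$ are invariant under the reflection $y\mapsto-y$. Applying \eqref{green} to the reflected functions gives the condition at the other end point.
\end{proof}

\begin{proposition}
\label{upper}
For every $F\in\mc W$ there are $G_k\in\mc C$ such that $G_k\to F$ in $L^2(\mu)$ and $\frac12\int\rmd\mu\,\|\nabla G_k\|_2^2\to\mc E(F)$.
\end{proposition}

\begin{proof}
By Theorem \ref{t2}(i) we may assume $F\in\mc C$. Let $L^2_0$ be the space of functions in $L^2(\bb T)$ with zero mean. Let $T_\xi\subset L^2_0$ consist of those that are constant on the domains of $\xi$. The projection of $\nabla F$ on $T_\xi$ has squared norm $\frac14\Gamma(F)$. We must therefore remove the component of $\nabla F$ orthogonal to $T_\xi$.

Let $\mc N$ be the set of limits in $L^2(\mu;L^2_0)$ of sequences $\nabla G_k$ with $G_k\in\mc C$ and $G_k\to0$ in $L^2(\mu)$. It is a closed subspace. It is stable under multiplication by $\mc C$, and hence by $L^\infty(\mu)$. Taking $G_k=k^{-1}\arctan(k\Psi)$ shows that $\id_{\{\Psi=0\}}\nabla\Psi\in\mc N$ for all $\Psi\in\mc C$.

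Near a point of $\Sigma_n$, $n\ge2$, we can use as coordinates the mass and $n-1$ other real Fourier coefficients. On this patch, every other real Fourier coefficient $f$ equals a smooth function $g_f$ of the coordinates. After a cutoff, $\Psi=f-g_f$ belongs to $\mc C$ and vanishes on the patch, so its gradient is orthogonal to $T_\xi$. These gradients span a closed subspace of $L_0^2$ of codimension at most $n-1=\dim T_\xi$. Hence they span $T_\xi^\perp$. On $\Sigma_0$ the same holds with $g_f=0$.

It follows that $\mc N$ contains every square integrable field with values in $T_\xi^\perp$. In particular it contains the orthogonal component of $\nabla F$. Subtracting the corresponding sequence from $F$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Proposition \ref{static}, the initial law has a bounded density with respect to the invariant measure $\mu_\epsilon$, and item (i) follows.

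Following \cite{KS}, we say that $F_\epsilon\in L^2(\mu_\epsilon)$ converges strongly to $F\in L^2(\mu)$ if for every $\delta>0$ there is $G\in\mc C$ with
\[
\|F-G\|_{L^2(\mu)}<\delta\;,\qquad\limsup_{\epsilon\to0}\|F_\epsilon-G\|_{L^2(\mu_\epsilon)}<\delta\;.
\]
Strong convergence implies convergence of the means, and it is preserved by products of uniformly bounded sequences. By Proposition \ref{static}, $g\circ\Pi\to g$ strongly for every bounded Borel function $g$ on $\Sigma$.

Let $R_\epsilon$ and $R$ be the resolvents at $1$ of $\mc E_\epsilon$ and $\mc E$. For $g\in\mc C$, the function $F_\epsilon=R_\epsilon g$ minimizes
\[
Q_\epsilon(F)=\mc E_\epsilon(F)+\int\!\rmd\mu_\epsilon\,(F^2-2gF)\;,
\]
and $Rg$ minimizes the analogous functional $Q$. The functions $F_\epsilon$ are uniformly bounded and have bounded energies. Every subsequence has a further subsequence along which $\bar F_\epsilon$ has a weak$^*$ limit $F$, and Proposition \ref{lower} applies to it. Hence $\liminf Q_\epsilon(F_\epsilon)\ge Q(Rg)$.

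By Proposition \ref{upper} and the weak convergence of $\mu_\epsilon$, there is $G\in\mc C$ with $\|G-Rg\|_{L^2(\mu)}<\delta$ and $\lim Q_\epsilon(G)<Q(Rg)+\delta^2$. Since
\[
\|G-F_\epsilon\|^2_{L^2(\mu_\epsilon)}\le Q_\epsilon(G)-Q_\epsilon(F_\epsilon)\;,
\]
we conclude that $R_\epsilon g\to Rg$ strongly. As resolvents are contractions, $R_\epsilon g_\epsilon\to Rg$ strongly whenever $g_\epsilon\to g$ strongly.

The semigroup at time $t>0$ is obtained by applying to the resolvent the function $x\mapsto\rme^{-t(1/x-1)}$. This function is a uniform limit of polynomials on $[0,1]$, so the semigroups converge in the same sense. Item (ii) now follows from the Markov property.

For (iii), items (i) and (ii) identify the finite dimensional distributions, and it suffices to prove tightness in the stationary case. By the Lyons-Zheng decomposition \cite[Section 5.7]{FOT}, an increment of $\langle\sigma^\epsilon(t),f\rangle$ is half the difference of increments of a forward and a backward Brownian motion, each of variance $\|f'\|_2^2$ per unit time. Therefore
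\[
\bb E|\hat\sigma^\epsilon_k(t)-\hat\sigma^\epsilon_k(t')|^4\le Ck^4|t-t'|^2\;,\qquad\bb E\|\sigma^\epsilon(t)-\sigma^\epsilon(t')\|^4_{-7/4}\le C|t-t'|^2\;.
\]
Kolmogorov's criterion and the compact embedding $H^{-7/4}\subset H^{-2}$ give tightness.
\end{proof}

\section{The limit process}
\label{sec:7}

Let $\mc W_0$ be the closure of $\mc C$ in $\mc W$. It is stable under multiplication by $\mc C$. Being a closed subspace, it contains every $L^2(\mu)$-limit of a sequence in $\mc W_0$ with bounded energies. In particular it contains the bounded Lipschitz functions on $H^{-1}(\bb T)$, since these are pointwise limits of functions in $\mc C$ with uniformly bounded values and gradients. For the same reason it contains the bounded Borel functions of $m$. Our aim is to show that $\mc W_0=\mc W$.

\subsection{A criterion}

For two profiles let $\mf d(\sigma,\sigma')=\sup_I|\int_I(\sigma-\sigma')|$, where $I$ ranges over the arcs of $\bb T$, including $\bb T$ itself.

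\begin{lemma}
\label{trunc}
If $G\in\mc W$ is bounded and Lipschitz for the distance $\mf d$, then $G\in\mc W_0$.
\end{lemma}

\begin{proof}
Let $\Omega_r$ be the set of profiles whose domains are all longer than $r<1$. Then $\mu(\Omega_r^c)\le Cr$. We claim that
\begin{equation}
\label{haj}
\mf d(\sigma,\sigma')\le Cr^{-1/2}\|\sigma-\sigma'\|_{-1}\qquad\text{for }\sigma,\sigma'\in\Omega_r\;.
\end{equation}
Write $\mf d=\mf d(\sigma,\sigma')$, and let $m_0$ be the difference of the masses. We may assume $\mf d>8|m_0|$. Let $g$ be the primitive of $\sigma-\sigma'-m_0$ with zero mean, so that $\|g\|_\infty\ge\frac7{16}\mf d$. It is enough to find an arc of length $cr$ on which $|g|\ge\mf d/4$.

If $\mf d\ge r$, such an arc exists because $g$ is $4$-Lipschitz. If $\mf d<r$, every arc on which $\sigma-\sigma'$ is a nonzero constant is shorter than $r/2$. Consequently each jump of either profile is an end point of an arc of length $r/2$ on which $\sigma=\sigma'$. The maximum of $|g|$ is attained at a jump, and $g$ varies by at most $\mf d/8$ on the adjacent arc. This proves \eqref{haj}.

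By \eqref{haj} and McShane's theorem, the restriction of $G$ to $\Omega_r$ extends to a function $G_r$ on $H^{-1}(\bb T)$ with the same bound and with Lipschitz constant $Cr^{-1/2}$. Then $G_r\in\mc W_0$, $G_r\to G$ in $L^2(\mu)$, and
\[
\mc E(G_r)\le\mc E(G)+Cr^{-1}\mu(\Omega_r^c)\le\mc E(G)+C\;.\qedhere
\]
\end{proof}

\subsection{Reduction to rotation invariant functions}

\begin{lemma}
\label{reduce}
Suppose that $\mc W_0$ contains every bounded, rotation invariant $F\in\mc W$ that vanishes on $\{|m|\ge1-\kappa\}$ for some $\kappa>0$. Then $\mc W_0=\mc W$.
\end{lemma}

\begin{proof}
Let $F\in\mc W$. By truncation we may assume that $F$ is bounded. Its restriction to $\Sigma_0=\{|m|=1\}$ is a function of $m$, and multiplication by a function of $m$ commutes with all $D_i$. So we may also assume that $F$ vanishes for $|m|\ge1-\kappa$.

We next remove the set $\{\hat\sigma_1=0\}$. For small $s$,
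\begin{equation}
\label{ball}
\mu\big(|\hat\sigma_1|\le s,\ |m|\le1-\kappa\big)\le Cs^2\log(1/s)\;.
\end{equation}
Indeed, on $\Sigma_2$ the coefficient $\hat\sigma_1$ is bounded away from zero when $|m|\le1-\kappa$. For $n\ge4$ we have $\pi\rmi\hat\sigma_1=\pm\sum_k(-1)^k\rme^{-2\pi\rmi\xi_k}$. Fix $n-4$ of the points, which have total volume $1/(n-4)!$, and let the other four range freely over $\bb T$. By Esseen's inequality \cite{E}, a sum of four independent uniform unit vectors falls in a given disc of radius $s$ with probability at most
\[
Cs^2\int_{\{t\in\bb R^2:\,|t|\le1/s\}}\!\rmd t\,J_0(|t|)^4\le Cs^2\log(1/s)\;,
\]
where $J_0$ is the Bessel function. Summing over $n$ gives \eqref{ball}.

Let $\theta_R(s)$ be equal to $2-R^{-1}\log\log(1/s)$ when this number lies in $[0,1]$, to $0$ for smaller $s$, and to $1$ for larger $s$. A dyadic decomposition and \eqref{ball} give
\[
\int_{\{|m|\le1-\kappa\}}\!\rmd\mu\;\theta_R'(|\hat\sigma_1|)^2\le\frac C{R^2}\sum_{\rme^R\le k\le2\rme^{2R}}\frac1k\le\frac CR\;.
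\]
Hence $\theta_R(|\hat\sigma_1|)F\to F$ in $\mc W$, and we may assume that $|\hat\sigma_1|$ is bounded below on the support of $F$.

Rotations act on $\mc W$ as a strongly continuous group of isometries. By Fej\'er's theorem, $F$ is a limit of linear combinations of its Fourier components under this action. Each component is the product of an integer power of $\hat\sigma_1/|\hat\sigma_1|$ and of a bounded, rotation invariant, complex valued element of $\mc W$. On the support, the first factor agrees with a complex valued function in $\mc C$. So each component lies in the complexification of $\mc W_0$.
\end{proof}

\subsection{An extension operator}

Fix $\kappa>0$. A profile modulo rotations is described by its \emph{word} $\ell=(\ell_1,\dots,\ell_n)$, the cyclic sequence of its lengths, with odd indices for the positive domains. On functions of the word, $D_i=\partial_{\ell_{i-1}}-\partial_{\ell_{i+1}}$. We allow words of any total length $\Lambda\le1$, and put $m=\ell_1-\ell_2+\dots-\ell_n$. We also allow zero entries. A word with a zero entry is identified with the word obtained by deleting this entry and adding its two neighbours.

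Let $S_N=\Sigma_0\cup\dots\cup\Sigma_N$. For a union $S$ of sets $\Sigma_n$, write $\|F\|_S^2=\int_S\rmd\mu\,(F^2+\frac18\Gamma(F))$. Let $\mc L_N$ be the space of rotation invariant functions $G$ on $S_N$ that vanish for $|m|\ge1-\kappa$, satisfy $\|G\|_{S_N}<\infty$, and are Lipschitz on each closed simplex of words of total length one with at most $N$ entries.

\begin{lemma}
\label{ext}
Let $N\ge2$ be even and $0<\eta\le\frac12\min(\kappa,\lambda^{-2})$. There is a linear map that extends every $G\in\mc L_N$ to a function $\tilde G\in\mc W_0$, whose restriction to each $S_{N'}$ belongs to $\mc L_{N'}$, and
\begin{equation}
\label{extb}
\|\tilde G\|^2_{\Sigma\setminus S_N}\le CN^3\sqrt\eta\int_{\Sigma_N}\!\rmd\mu\,\big(\Gamma(G)+\eta^{-2}G^2\big)\;,
\end{equation}
with $C$ independent of $N$, $\eta$ and $G$.
\end{lemma}

\begin{proof}
\emph{Step 1: definition.} For a word with at most $N$ entries, put
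\[
\tilde G(\ell)=\Big(1-\frac{1-\Lambda}\eta\Big)^+G(\tilde\ell)\;.
\]
Here $\tilde\ell$ is obtained by dilating the odd and the even entries separately, so that their sums become $\frac12(1+m)$ and $\frac12(1-m)$. We put $\tilde G=0$ if $|m|\ge1-\kappa$ or $\Lambda\le1-\eta$. On the support of $\tilde G$ both dilation factors lie in $[1,2]$. So $\tilde G$ is Lipschitz on these words, and it equals $G$ when $\Lambda=1$.

For a word with more than $N$ entries, define recursively
\[
\tilde G(\ell)=\tilde G(\ell_1-t,\dots,\ell_n-t)\;,\qquad t=\min_i\ell_i\;.
\]
The word on the right has a zero entry and the same value of $m$. By induction on $n$, $\tilde G$ is continuous on the closed set of words with $n$ entries and respects the identifications.

This procedure shrinks all domains at unit speed and deletes those that vanish, until $N$ are left. For a block $\mc B$ of an odd number of consecutive entries, let $\ell(\mc B)$ be their alternating sum, starting with a plus sign. By induction on the number of deletions, after a total time $t$ each entry has the form $\ell(\mc B)-t$. Consequently the words with $n>N$ entries are covered by finitely many closed polyhedra, on each of which the entries of the final word $\ell'$ are
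\begin{equation}
\label{blocks}
\ell'_k=\ell(\mc B_k)-\ell(\mc B_*)\;,\qquad k=1,\dots,N\;,
\end{equation}
for fixed blocks $\mc B_k$ and $\mc B_*$.

\smallskip\noindent
\emph{Step 2: Lipschitz continuity.} Let $\sigma,\sigma'\in\Sigma$ and $\mf d=\mf d(\sigma,\sigma')$. Consider the maximal arcs on which $\sigma'-\sigma$ is a nonzero constant; each has length at most $\mf d/2$. For $r\in[0,1]$, define $\sigma_r$ by replacing $\sigma$ with $\sigma'$ on the initial fraction $r$ of each such arc. The word of $\sigma_r$ is affine in $r$. Each alternating sum is, up to its sign, the integral of $\sigma_r$ between two of its jumps. It changes at a rate at most $\mf d+2\cdot\mf d/2$, the second term coming from the two ends. By \eqref{blocks}, the entries of the final word change at a rate at most $4\mf d$. Hence $\tilde G$ is Lipschitz for $\mf d$ on all of $\Sigma$. Once \eqref{extb} is proved, Lemma \ref{trunc} gives $\tilde G\in\mc W_0$.

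\smallskip\noindent
\emph{Step 3: a pointwise bound.} Let $\ell$ be a word with more than $N$ entries, let $\ell'$ be its final word, and let $\mc K$ be the value of $\Gamma(G)+\eta^{-2}G^2$ at the dilated word $\tilde\ell'$. We put $\mc K=0$ if $\ell'$ has total length at most $1-\eta$. The field $D_i$ preserves $m$ and changes each alternating sum at a rate at most $1$. By \eqref{blocks} it changes each entry of $\ell'$ at a rate at most $2$.

The resulting variation of $\tilde\ell'$ has $\ell^1$ norm at most $CN$, and it sums to zero over the odd and over the even entries. It is therefore a combination of the fields $D_k$ with coefficients bounded by $CN$. Since $\sum_k|D_kG|\le\Gamma(G)^{1/2}$, we get $(D_i\tilde G)^2\le CN^2\mc K$ almost everywhere.

Consider one step $\ell\mapsto\ell^{(1)}$, in which the entry $j$ is deleted. Then $D_j\tilde G(\ell)=0$. If $i\notin\{j-1,j,j+1\}$, the step maps $D_i$ to the field that translates the same domain in $\ell^{(1)}$, and this domain has become shorter. Hence
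\begin{equation}
\label{step}
\Gamma(\tilde G)(\ell)\le\Gamma(\tilde G)(\ell^{(1)})+CN^2\mc K\,\Big(\frac1{\ell_{j-1}}+\frac1{\ell_{j+1}}\Big)\;.
\end{equation}
At the final word, $\Gamma(\tilde G)(\ell')\le8\mc K$ and $\tilde G(\ell')^2\le\mc K$.

\smallskip\noindent
\emph{Step 4: integration.} Let $\mf m_{n,\Lambda}$ be the Lebesgue measure on the profiles with $n$ jumps on a circle of length $\Lambda$. Parametrize such a profile by the position of its shortest domain, by the length $t$ of this domain, and by the shrunken profile, with the origin placed at the point of deletion. This change of variables has unit Jacobian. On rotation invariant functions it gives
\begin{equation}
\label{rec}
\mf m_{n,\Lambda}=\Lambda\,\rmd t\otimes\mf m_{n-2,\Lambda-nt}\;.
\end{equation}

In these variables $\ell_{j\pm1}=t+y_\pm$, where $y_\pm$ are the distances from the origin to the two adjacent jumps of the shrunken profile. The measure $\mf m_{n-2,\Lambda-nt}$ and the function $\mc K$ are rotation invariant. So we may replace $1/\ell_{j\pm1}$ by its average over the position of the origin. On the support of $\mc K$ the circle has length at least $\frac12$, and this average is at most $2n\log(1+1/t)\le Cn\,t^{-1/2}$.

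On $\Sigma_{N+2k}$, iterate \eqref{step} and \eqref{rec} $k$ times. On the support of $\mc K$, each of the $k$ times is at most $\eta$. The final dilation preserves $m$ and increases volumes, so it maps $\mf m_{N,\Lambda}$ to a measure bounded by $\mf m_{N,1}$, on rotation invariant functions. We obtain
\[
\|\tilde G\|^2_{\Sigma_{N+2k}}\le C\lambda^{2k}\Big(\eta^k+kN^2(N+2k)\,\eta^{k-\frac12}\Big)\int_{\Sigma_N}\!\rmd\mu\,\big(\Gamma(G)+\eta^{-2}G^2\big)\;.
\]
Summing over $k\ge1$ gives \eqref{extb}.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

Let $F$ be as in Lemma \ref{reduce}. We first show, by induction on $N$, that the restriction of $F$ to $S_N$ is a limit of functions in $\mc L_N$ for the norm $\|\cdot\|_{S_N}$. For $N=2$ this is clear, since the restriction is a function of $m$.

Let $N\ge4$, and let $G_k\in\mc L_{N-2}$ converge to $F$ on $S_{N-2}$. By Lemma \ref{ext} with a fixed $\eta$, the extensions $\tilde G_k$ form a Cauchy sequence for $\|\cdot\|_{S_N}$. Let $F^\flat$ be the difference between $F$ and their limit. It vanishes on $S_{N-2}$, and hence at both ends of almost every slide in $\Sigma_N$. It remains to approximate $F^\flat$.

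Along a slide of the $i$-th domain $\ell_i$ is constant, and the Cauchy-Schwarz inequality gives
\[
\frac1{\delta^2}\int_{\Sigma_N\cap\{\ell_{i\pm1}\le2\delta\}}\!\rmd\xi\,\frac{(F^\flat)^2}{\ell_i}\le4\int_{\Sigma_N\cap\{\ell_{i\pm1}\le2\delta\}}\!\rmd\xi\,\frac{(D_iF^\flat)^2}{\ell_i}\;,
\]
for either choice of the sign. The right side tends to zero with $\delta$. Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Since $D_i$ changes only $\ell_{i-1}$ and $\ell_{i+1}$, the last bound shows that $F^\flat\prod_j\chi(\ell_j/\delta)\to F^\flat$ for $\|\cdot\|_{S_N}$. These functions have compact support in the open simplex. A further cutoff in $m$ and a convolution in the lengths approximate them by elements of $\mc L_N$. This completes the induction.

Now take $N$ large and $\eta=N^{-8}$. Let $G\in\mc L_N$ tend to $F$ on $S_N$, and apply Lemma \ref{ext}. The squared distance from $F$ to $\mc W_0$ is then at most
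\[
2\|F\|^2_{\Sigma\setminus S_N}+\frac CN\Big(\mc E(F)+N^{16}\,\|F\|_\infty^2\,\frac{\lambda^N}{N!}\Big)\;.
\]
This tends to zero as $N\to\infty$, so $F\in\mc W_0$. Item (i) follows from Lemma \ref{reduce}.

For (ii), note that on $\Sigma_n$, $n\ge2$, the fields $D_i$ span a space of dimension $n-1$. This is the tangent space to the level sets of $m$, and these level sets are connected. So if $\mc E(F)=0$, then $F=f_n(m)$ on $\Sigma_n$. The condition at the end points of the slides gives $f_n=f_{n-2}$ almost everywhere for $n\ge4$, and $\Sigma_0=\{|m|=1\}$. Thus $F$ is a function of $m$. Conversely, functions of $m$ have zero energy, and the convergence of $P_tF$ follows from the spectral theorem.
\qed

\begin{proof}[Proof of Corollary \ref{cor}]
By Proposition \ref{static}, the fourth moments of $\hat\sigma_k^\epsilon(t)$ are uniformly bounded. Theorem \ref{t1} with $B=\Sigma$ then shows that the correlation converges to $\int\rmd\mu\,\hat\sigma_{-k}P_t\hat\sigma_k$. This is the Laplace transform of a nonzero finite measure on $[0,\infty)$. Since $\mu(\hat\sigma_k\,|\,m)=0$ by rotation invariance, Theorem \ref{t2}(ii) shows that this measure has no atom at zero.
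\end{proof}

\appendix

\section{}
\label{sec:A}

\subsection{Proof of Lemma \ref{drift}}

The eigenvalue equation for $\psi$ gives
\[
\epsilon b'=(1-a^2)^2-2\epsilon E-b^2\;,\qquad\epsilon b''=4a(a^2-1)-2bb'\;.
\]
As $a\downarrow-\frac12$ we have $b\to+\infty$ and $b'\to-\infty$. On $(-\frac12,\frac12]$, the first equation gives $b'>0$ wherever $b=\frac12$, so $b\ge\frac12$. The second then gives $\epsilon b''\le\frac32-2<0$ wherever $b'=2$, so $b'\le2$.

On $[\frac12,2]$ the assertions follow from \eqref{wkb}, which gives $b=1-a^2+O(\epsilon)$ and $b'=-2a+O(\epsilon)$.

On $[2,\infty)$ the function $\psi$ is convex, positive and square integrable, so $b<0$. The function $f=1-a^2-b$ satisfies $\epsilon f'\ge f^2$ wherever $f\ge1$. Since it does not blow up, $f<1$, that is, $|b|<a^2$. Finally, wherever $b'\ge-1$ we have $\epsilon b''\ge4a(a^2-1)-2a^2\ge16$. If this happened at one point, $b'$ would increase to $+\infty$, which contradicts $b<0$. Hence $b'<-1$ on $[2,\infty)$.
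\qed

\subsection{Proof of Lemma \ref{shape}}

Lemma \ref{drift} gives
\[
(a-1)\,b(a)\le-c(a-1)^2+C\epsilon\;.
\]
By It\^o's formula and Young's inequality, $\bb E(X(x)-1)^8\le C(\epsilon^4+\rme^{-cx})$. This implies (i).

By \eqref{wkb}, $b\to1-a^2$ locally uniformly on $(-\frac12,\infty)$. Since $b\ge\frac12$ near $-\frac12$, a path started at $-\frac12$ reaches $-\frac12+\delta$ before time $3\delta$, with probability tending to one. Gronwall's lemma then shows that $X$ converges in probability, uniformly on bounded intervals, to the solution $\tanh(x\pm\alpha)$ of $\varphi'=1-\varphi^2$. For a distant unit interval, apply the same argument from its left end, where $X$ is close to $1$ by (i).

On an interval of length at most $6K$ contained in $[x_0,\infty)$, item (i) bounds the expected integral of the $p$-th power of the difference by $C(K\epsilon^{p/2}+\rme^{-cx_0})$, for $p=3,4$. Letting $\epsilon\to0$ and then $x_0\to\infty$ completes the proof of (ii).

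For (iii), let $a=X(\tau-K)$. The law of the path on $[0,\tau-K]$ under $\mathbf P_\tau$ has the density
\[
\frac{\psi(\frac12)\,q_K(a)}{\psi(a)\,q_\tau(\frac12)}
\]
with respect to the law of $X$ started at $\frac12$. The reversed first passage measure, multiplied by $\psi(a)/c_\epsilon$, is the law of $X$ started at $-\frac12$. This follows from the symmetry of the bridge measures, on letting the starting point of $X$ decrease to $-\frac12$. The corresponding density for the reversed path is therefore
\[
\frac{c_\epsilon\,k_K(\frac12,a)}{\psi(a)\,q_\tau(\frac12)}\;.
\]
By Lemma \ref{mix}, both densities are $1+o(1)$ on the event $\{a\in[0,2]\}$. By (i), this event has probability tending to one.
\qed

\end{document}
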